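# Mazur's principle in higher dimension for reducible residual representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_d$ over a CM field, and let $\bar\rho$ be its Galois representation modulo a prime $l>d$. Suppose that $\pi$ is square integrable at a place $v_0\nmid l$. We prove level lowering when $\bar\rho$ is a sum of any number of distinct conjugate self-dual irreducible representations, under conditions on its cyclotomic twists. More precisely, away from $l$ and $v_0$, every inertial type which is allowed locally is realised by a cuspidal representation congruent to $\pi$. The weight and the other types are preserved, no auxiliary place is needed, and nothing is assumed about $\pi$ at $l$.

## Introduction

One would like to read off the levels at which a mod $l$ Galois representation is automorphic from its restrictions to decomposition groups. For classical modular forms the basic case is the following.

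**Theorem** (Mazur's principle, [Ri, Theorem 6.1]). *Let $l$ be odd, and let $p\nmid Nl$ be a prime with $p\not\equiv1 \bmod l$. An irreducible mod $l$ representation which is modular of level $\Gamma_0(Np)$ and unramified at $p$ is modular of level $\Gamma_0(N)$.*

Boyer [B1] gave a version in dimension $d$, using the Shimura varieties of Kottwitz–Harris–Taylor. Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation of $GL_d$ over a CM field $F$, with semisimplified residual representation $\bar\rho$. Suppose that $\pi$ has Iwahori-fixed vectors at a place $v\nmid l$ split over the totally real subfield $F^+$. The Jordan blocks of tame inertia, modulo $l$ and in characteristic zero, give partitions $\underline d_{\bar\rho,v}\le \underline d_{\pi,v}$. Boyer's main theorem assumes that $\bar\rho$ is irreducible, that this inequality is strict, and that a further local condition holds. It lowers the level at $v$ by one step, at the cost of raising it at an auxiliary place.

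Our main purpose is to remove the irreducibility assumption. The full result, Theorem 1.3.1, treats all inertial types at several places at once. Here is a special case.

**Theorem.** *Suppose that $[F(\zeta_l):F]>d$ and that $\pi$ is a twist of the Steinberg representation at a place prime to $l$ and different from $v,v^c$. Suppose that the irreducible constituents of $\bar\rho$ are conjugate self-dual and that $\bar\rho|_{G_{F(\zeta_l)}}$ is multiplicity free. Then $\bar\rho$ comes from an RACSDC representation $\pi'$ with the weight of $\pi$, with the types of $\pi$ outside $\{v,v^c\}$, and with unipotent monodromy $\underline d_{\pi',v}=\underline d_{\bar\rho,v}$.*

For example, $\bar\rho$ may be a sum of $d$ characters.

For irreducible $\bar\rho$, the geometric method is also developed in [He], [B2] and [B3]. Lifts of prescribed type are constructed in [Ge] and [BLGGT] by the method of Khare–Wintenberger [KW], assuming a large residual image and a condition at $l$ such as potential diagonalizability. For reducible $\bar\rho$, the closest results are the lifting theorems of Thorne [Th] and Allen–Newton–Thorne [ANT]. These require $\pi$ to be ordinary at $l$ and Steinberg at some place, and they restrict the residual image further. Dotto and Thorne [DT] use Mazur's principle for residually reducible representations of rank two.

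The proof takes place on a definite unitary group and has three steps.

- We deform the space of automorphic forms by means of Taylor–Wiles places with arbitrary Frobenius $\phi$. At these places tame inertia $\tau$ is subject to $\rho(\tau)=1+x\rho(\phi)$. This equation imitates the holonomy perturbations of gauge theory [Fl], and the limit is taken along an ultrafilter as in [Sc]. We then apply the connectedness argument of Skinner–Wiles [SW], bounding the reducible locus with square integrable places as in [Th] and [ANT].
- The deformed module is self-dual, a property of patched modules exploited by Manning [Ma]. Together with multiplicity one, this yields level raising by a parity argument.
- Taylor's comparison of special fibres [Ta], in Shotton's quantitative form [Sh], turns these inequalities into equalities. This lowers the level without changing the components at $l$.

The natural goal is the same conclusion for every sum of distinct conjugate self-dual irreducibles having no non-zero map to its Tate twist. We do not reach it when $l\le d$, nor in the cases with cyclotomic twists excluded in Theorem 1.3.1. Some irreducible cases allowed in [B1] are therefore not covered.

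## 1. Monodromy, types and change of level

### 1.1. Background on representations of $GL_d(K)$

Let $K$ be a finite extension of some $\mathbb Q_p$, with residue field of order $q$. Coefficients have characteristic zero. The *type* of a Weil–Deligne representation is the isomorphism class of the pair formed by its restriction to inertia and its monodromy operator. The type of an irreducible representation of $GL_d(K)$ is that of its parameter. We use three standard facts about an irreducible generic $\pi$.

**(a)** Its restriction to $GL_d(\mathcal O_K)$ depends only on its type $\mathsf t$. We write $m(\sigma,\mathsf t)=\dim(\pi\otimes\sigma)^{GL_d(\mathcal O_K)}$. The multiplicities of the Schneider–Zink types form a unitriangular matrix [Sh, §§3–4]. Hence there is a virtual representation $\sigma_{\mathsf t}$ with $m(\sigma_{\mathsf t},\mathsf t')=\delta_{\mathsf t,\mathsf t'}$.

**(b)** It has Iwahori-fixed vectors if and only if its type is unipotent, that is, given by a partition $\lambda$ of $d$. It then has fixed vectors under the parahoric subgroup with blocks $\underline m$ if and only if $\underline m\le\lambda^*$, where $\lambda^*$ is the conjugate partition [B1, §1.1].

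**(c)** If $c$ is its conductor, the group $J_1(c)\subset GL_d(\mathcal O_K)$ of matrices with last row $\equiv(0,\dots,0,1)\bmod\varpi_K^c$ fixes exactly a line [JPSS]. This group is conjugate to its transpose by $\operatorname{diag}(\varpi_K^c,\dots,\varpi_K^c,1)$.

Let $\mathrm{Iw}$ be the Iwahori subgroup, $\mathcal H$ its Hecke algebra, and $w_\circ$ the longest permutation. The translations $g$ with $\ell(w_\circ g)=\ell(w_\circ)+\ell(g)$ form a closed Weyl chamber. We use it to define the Bernstein generators $X_1,\dots,X_d$. With a suitable numbering,
$$(T_i-q)(T_i+1)=0,\qquad T_iX_iT_i=qX_{i+1}.$$
We normalise so that $\prod_j(t-X_j)$ acts on $\pi^{\mathrm{Iw}}$ by the characteristic polynomial of Frobenius.

*Remark.* Suppose that a representation has a pairing, perfect at each principal congruence level, for which the adjoint of $g$ is ${}^tg$. Since ${}^t\mathrm{Iw}=w_\circ\mathrm{Iw}\,w_\circ$, the pairing $\langle m,w_\circ T_{w_\circ}m'\rangle$ on Iwahori invariants is perfect. The $T_i$ and $X_j$ are self-adjoint for it. Indeed $T_{w_\circ gw_\circ}T_{w_\circ}=T_{w_\circ}T_g$ when $g$ is a simple reflection or lies in the above chamber. The same holds for a module over the Hecke algebra of one principal congruence subgroup.

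**1.1.1. Lemma.** *Let $A$ be a local domain containing the coefficient field. Let $M$ be a finite free $A$-module with an action of $\mathcal H$, absolutely irreducible over $\operatorname{Frac}A$. Assume that $M$ has a perfect $A$-bilinear pairing for which the $T_i$ and $X_j$ are self-adjoint, and that $\prod(t-X_j)=\prod(t-\alpha_j)$ on $M$, with $\alpha_j\in A$ residually distinct.*

*Let $\mathcal I$ be a set of indices such that $\alpha_i\ne q^{\pm1}\alpha_j$ whenever $i\in\mathcal I$ and $j\notin\mathcal I$. Then for all such $i,j$, the element $(\alpha_i-q\alpha_j)(\alpha_j-q\alpha_i)$ is a unit times a square in $A$.*

*Proof.* The module $M$ is the orthogonal sum of its weight spaces for the $X_j$, indexed by orderings of the $\alpha_j$. Each has rank at most one, because the generic fibre is a quotient of a principal series. The operator $\varphi_k=T_kX_k-X_kT_k$ exchanges the entries $k,k+1$ of a weight, has adjoint $-\varphi_k$, and satisfies
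$$\varphi_k^2=(X_k-qX_{k+1})(X_{k+1}-qX_k).$$
So in a weight which occurs, we may exchange adjacent entries when exactly one of them is indexed by $\mathcal I$. Some weight therefore occurs with $\alpha_i,\alpha_j$ in adjacent positions $k,k+1$.

Let $e_1$ generate its weight space, and write $\varphi_ke_1=ye_2$, where $e_2$ generates the exchanged one. Then
$$y^2\langle e_2,e_2\rangle=-(\alpha_i-q\alpha_j)(\alpha_j-q\alpha_i)\langle e_1,e_1\rangle,$$
and both $\langle e_1,e_1\rangle$ and $\langle e_2,e_2\rangle$ are units. ∎

### 1.2. Galois representations and local lifts

Fix $d\ge2$, a prime $l>d$ and an isomorphism $\overline{\mathbb Q}_l\simeq\mathbb C$. Let $L/\mathbb Q_l$ be a large finite extension, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $k$. Let $\epsilon$ be the cyclotomic character.

An RACSDC representation $\pi$ has a semisimple Galois representation $\rho_\pi$ with $\rho_\pi^c\simeq\rho_\pi^\vee(1-d)$ and distinct Hodge–Tate weights. At every finite place, $\rho_\pi$ is pure and compatible with the local Langlands correspondence [Ca]. It extends to
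$$r_\pi:G_{F^+}\to\mathcal G_d(\overline{\mathbb Z}_l)$$
with multiplier $\mu=\epsilon^{1-d}\delta_{F/F^+}^d$; see [CHT, §2.1] for the group $\mathcal G_d$, and [BLGGT, §2.1]. All lifts below have multiplier $\mu$.

We call the semisimplified reduction $\bar\rho=\bar\rho_1\oplus\dots\oplus\bar\rho_s$ *elliptic* if the $\bar\rho_i$ are absolutely irreducible, pairwise non-isomorphic, and satisfy $\bar\rho_i^c\simeq\bar\rho_i^\vee(1-d)$. Assume this from now on.

In the reduction $\bar r$ of $r_\pi$, no irreducible $G_F$-subspace is isotropic, since it would otherwise occur twice. So $\bar r$ is the orthogonal sum of the $\bar\rho_i$, each with a pairing which is unique up to a scalar. Thus $\bar r$ is unique up to conjugacy, and it is Schur in the sense of [CHT]. Its centraliser in $GL_d$ is $\Theta=\{\pm1\}^s$, and $H^0(G_{F^+},\operatorname{ad}\bar r)=0$. The same argument, applied to irreducible constituents, shows that every semisimple conjugate self-dual representation with semisimplified reduction $\bar\rho$ extends to a lift of $\bar r$.

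Let $u$ be a finite place of $F^+$. If $u\nmid l$, a *component at $u$* is the closure of an irreducible component of the generic fibre of the lifting ring of $\bar r|_{G_u}$. If $u\mid l$, we use instead the rings of potentially semistable lifts with the Hodge–Tate weights of $\rho_\pi$. We enlarge $L$ so that the components considered are geometrically irreducible. By [Ki] and [BG, §3.3] they have dimension
$$1+d^2\quad(u\nmid l),\qquad 1+d^2+[F_u^+:\mathbb Q_l]\,d(d-1)/2\quad(u\mid l).$$

**1.2.1. Lemma.** *A pure lift lies on a unique component. Its type is the type of all points in a dense open subset of the generic fibre of that component.*

*Proof.* A pure Weil–Deligne representation has no non-zero map to its Tate twist, so the point is regular [BG, §3.3]. Over the completed local ring, decompose the universal Weil–Deligne representation according to the Frobenius weights at the closed point. The powers of the monodromy operator which are isomorphisms by purity remain so, by Nakayama's lemma. This determines its Jordan type on each inertial isotypic part. ∎

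We therefore speak of the type of a component. At a split place $v\nmid l$, the lifting ring $R_v$ is reduced and flat, and the type of any lift is the type of some component [Sh, §§2–3].

**1.2.2. Proposition.** *Let $v\nmid l$ be split, with $q=q_v\equiv1\bmod l$ and $\bar\rho|_{G_v}$ trivial.*

1. *For each partition $\lambda$ there is exactly one component $C_\lambda$ of unipotent type $\lambda$. The reduced special fibres $\overline C_\lambda$ are irreducible and pairwise distinct.*
2. *Let $\chi$ be a character of $\mathrm{Iw}$ given by $d$ distinct characters of order dividing $l$. Let $\sigma_\chi,\sigma_1$ be the inductions of $\chi,1$ to $GL_d(\mathcal O_v)$. Exactly one component $C_\chi$ has $m(\sigma_\chi,C_\chi)\neq0$. This multiplicity is $1$, and as cycles*
$$[C_\chi\otimes k]=\sum_\lambda m(\sigma_1,C_\lambda)\,[C_\lambda\otimes k].$$
3. *Let $\lambda$ be obtained from $\lambda'$ by merging two parts. There is an $\mathcal O$-point $z_v$, with distinct Frobenius eigenvalues, at which $R_v[1/l]$ has completion $L[[a,b,s_1,\dots,s_{d^2-1}]]/(ab)$. The branch $b=0$ lies in $C_{\lambda'}$, and the branch $a=0$ lies in $C_\lambda$. On $b=0$, the Frobenius eigenvalues admit a set $\mathcal I$ as in Lemma 1.1.1, with $a=\alpha_i-q\alpha_j$ for some $i\in\mathcal I$, $j\notin\mathcal I$.*

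*Proof.* By [Ta, Proposition 3.1], the lifts of the type selected by $\sigma_\chi$ form one component. By the same result, each component of the special fibre of the unipotent lifting ring lies on a unique component of that ring.

The reduced special fibre of the unipotent ring is the completion at the origin of the cone of commuting pairs of matrices whose second member is nilpotent. The components of this cone are indexed by the nilpotent orbits. They are themselves cones, so they stay irreducible on completion. Each $\lambda$ is the type of a lift, and (1) follows by counting.

Shotton's theorem [Sh, Theorem 4.6] says that the cycle $\sum_Cm(\sigma,C)[C\otimes k]$ depends only on the reduction of $\sigma$. This gives (2).

For (3), take Frobenius diagonal, with eigenvalues in geometric progressions of ratio $q$, of lengths the parts of $\lambda$, and with general first terms in $1+\varpi\mathcal O$. Take a monodromy operator divisible by $\varpi$ which links all consecutive terms except one pair $(i,j)$, so that it has type $\lambda'$.

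In a deformation, Frobenius can be diagonalised. The monodromy has one entry $n_{i'j'}$ for each consecutive pair, subject only to $n_{i'j'}(\alpha_{i'}-q\alpha_{j'})=0$. All these entries are units except $b=n_{ij}$. For $\mathcal I$ take the $\lambda'$-progression containing $i$. ∎

### 1.3. Statement of the main theorem

Let $F'\subset F(\zeta_l)$ be the extension of $F$ cut out by the characters $\bar\epsilon^{\,a}$ such that $\bar\rho(a)\simeq\bar\rho$. Thus $F'=F$ unless $\bar\rho$ has a non-trivial cyclotomic self-twist.

**1.3.1. Theorem.** *Let $\pi$ be an RACSDC representation of $GL_d(\mathbb A_F)$, with residual representation $\bar\rho=\bigoplus\bar\rho_i$. Assume that:*

1. *$\bar\rho$ is elliptic, and $\bar\rho_i\not\simeq\bar\rho_j(a)$ for $i\ne j$ and $a\in\mathbb Z$;*
2. *$l>d$, and $\bar\rho_i\not\simeq\bar\rho_i(1)$ for all $i$;*
3. *either (i) $\bar\rho|_{G_{F(\zeta_l)}}$ is absolutely irreducible, or (ii) there is a finite place $v_0\nmid l$ of $F'$ such that the local base change of $\pi$ to $F'_{v_0}$ is square integrable.*

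*Let $\Sigma$ be a finite set of finite places of $F^+$ prime to $l$, not containing the place below $v_0$ in case (ii). Choose any component $C_u$ at each $u\in\Sigma$.*

*Then there is an RACSDC representation $\pi'$ with the weight of $\pi$ such that $r_{\pi'}$ lifts $\bar r$, lies on $C_u$ for $u\in\Sigma$, and lies on the same component as $r_\pi$ at every other finite place.*

Condition 2 is automatic if $[F(\zeta_l):F]>d$. Condition 3(ii) holds if $\pi$ is a twist of the Steinberg representation at a place prime to $l$. It also holds if $F'=F$ and $\pi$ is square integrable at such a place.

**1.3.2. Corollary.** *Under these hypotheses, let $v$ be a place of $F$, split over $F^+$, whose restriction is allowed in $\Sigma$. Consider the RACSDC representations $\pi'$ with residual representation $\bar\rho$, with the weight of $\pi$, and with the types of $\pi$ outside $\{v,v^c\}$.*

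1. *The types of the $\pi'_v$ are exactly the types of the characteristic zero lifts of $\bar\rho|_{G_v}$. One of the $\pi'_v$ has conductor equal to the Artin conductor of $\bar\rho|_{G_v}$.*
2. *Suppose $\bar\rho$ is unipotent on inertia at $v$. Some $\pi'_v$ has fixed vectors under the parahoric subgroup with blocks $\underline m$ if and only if $\underline m\le\underline d_{\bar\rho,v}^{\,*}$.*

*Proof.* Apply the theorem and Lemma 1.2.1. The minimally ramified lifts of [CHT, §2.4.4] preserve the conductor, and in the unipotent case the Jordan type. Part 2 then follows from §1.1(b). ∎

Now take the setting of [B1]. Thus $F=EF^+$ with $E$ imaginary quadratic, and $G/\mathbb Q$ is the similitude group of [HT] attached to a division algebra $B$. Let $\Pi$ be a $\xi$-cohomological automorphic representation of $G$ of level $I=\prod I_x$, parahoric at $v$, with residual representation $\bar\rho$.

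**1.3.3. Corollary.** *Assume conditions 1 and 2. Assume either 3(i), or that $B$ ramifies at a place $v_0\nmid l$ and that $F'=F$ or $\Pi_{v_0}$ is a character. Then $\bar\rho$ comes from a $\xi$-cohomological $\Pi'$ of a level $I'$ such that:*

- *$I'_v$ is parahoric with blocks $\underline d_{\bar\rho,v}^{\,*}$;*
- *$I'$ agrees with $I$ in all other factors at primes split in $E$.*

*The Galois representations of $\Pi$ and $\Pi'$ have the same types outside $\{v,v^c\}$.*

At primes not split in $E$ we assert only this equality of types.

*Remark.* Level lowering does not hold for arbitrary reducible $\bar\rho$, as classical forms already show. The form $\eta(z)^6\eta(3z)^6$ has residual representation $1\oplus\bar\epsilon^{\,5}$ modulo $13$. It satisfies the level raising condition at $5$, so by [Di] the same representation comes from a newform of weight $6$ and level $5$ or $15$. The only one of level $5$ has $a_2=2\not\equiv33 \bmod 13$. So the level is $15$, and the prime $3$ cannot be removed. After base change and twisting, the two constituents are exchanged by conjugate duality, so this example is not elliptic.

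## 2. Deformation of the spaces of automorphic forms

### 2.1. Forms on a definite unitary group

Until §3.4 we keep conditions 1 and 2 and make the following assumptions. They will be achieved by base change.

- $F/F^+$ is unramified at all finite places. The representation $\pi$ is unramified outside a finite set $S=S_l\sqcup S_0\sqcup\Sigma$ of split places of $F^+$, where $S_l$ is the set of places above $l$.
- Each $v\in\Sigma$ is as in Proposition 1.2.2, and $\pi_v$ has unipotent type.
- Either 3(i) holds and $S_0=\emptyset$, or $S_0$ consists of at least $\kappa:=d^2+2$ places, completely split in $F'$, at which $\pi$ is square integrable.

We identify a split place with a chosen place of $F$ above it. Let $U/F^+$ be the unitary group of the form $\sum x_i\bar x_i$, and put $G_S=\prod_{u\in S}GL_d(F_u)$. Entrywise conjugation $g\mapsto\bar g$ is an automorphism of $U$. At split places it becomes $g\mapsto{}^tg^{-1}$.

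Choose a torsion-free principal congruence subgroup $J_l$ at $S_l$ with $\pi^{J_l}\ne0$, and put $J=J_l\times\prod_{u\in S_0\cup\Sigma}GL_d(\mathcal O_u)$. Choose a principal congruence subgroup $J'\subset J$ with two properties.

- It acts trivially on $\sigma_1,\sigma_\chi$ at $\Sigma$, and on the constituents of $\sigma_{\mathsf t(\pi_u)}$ for $u\in S_0$.
- At each place it lies in $J_1(c)$ for the conductors $c$ of the following finitely many types: those with $J_l$-fixed vectors at $S_l$, that of $\pi$ at $S_0$, and the unipotent ones at $\Sigma$.

Let $\xi$ be a lattice in the algebraic representation attached to the weight of $\pi$. Let $H\in\{J,J'\}$, and let $W$ be a stable lattice in $\xi\otimes\sigma$, where $\sigma$ is a representation of $H/J'$ over $L$. We write $\mathcal S(H,W)$ for the $W$-valued automorphic forms on $U$ of level $H\prod_{u\notin S}U(\mathcal O_u)$. These, and the similar spaces below, are always localised at the maximal ideal defined by $\bar\rho$ in the unramified Hecke algebra at split places. The arithmetic stabilisers are trivial because $J_l$ is torsion-free.

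Let $W^*$ be the dual of $W$, with the action given by $\langle hw,w'\rangle=\langle w,{}^thw'\rangle$. The sum over the double coset space
$$[f,f']=\sum_g\langle f(g),f'(\bar g)\rangle\tag{1}$$
pairs $\mathcal S(H,W)$ and $\mathcal S(H,W^*)$ perfectly. The adjoint of a Hecke operator at a split place is its transpose, so the unramified operators are self-adjoint. Note that $\xi^*[1/l]\simeq\xi[1/l]$.

We use Labesse's results [La, Corollaire 5.3, Théorèmes 5.4 and 5.9]. An automorphic representation $\Pi$ of $U$, unramified at the inert places, has an isobaric base change, compatible with local base change at all finite places. If this base change is cuspidal, then $\Pi$ has multiplicity one. The representation $\pi$ arises in this way.

If $\Pi$ contributes to our spaces, conditions 1 and 2 exclude residual summands in its base change. So $\Pi$ is generic at the split places, $\rho_\Pi$ is pure, and $\rho_\Pi$ extends to a lift of $\bar r$.

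For $u\in S_0\cup\Sigma$, let $R_u$ be the full lifting ring. For $u\in S_l$, let $R_u$ be the reduced union of the components whose type admits $J'_u$-fixed vectors. Put
$$R^{\rm loc}=\widehat{\bigotimes}_{u\in S}R_u,\qquad\delta=[F^+:\mathbb Q]\,d(d-1)/2 .$$
After enlarging $L$, the components of $R^{\rm loc}$ and of its special fibre are products of local ones [BLGHT, Lemma 3.3]. Those of $R^{\rm loc}$ have dimension $1+d^2|S|+\delta$.

### 2.2. Auxiliary places

Fix a non-principal ultrafilter on the integers $N\ge1$. "Almost all $N$" refers to it. For an extension $M/F^+$, put $\Gamma_M=\prod_NG_M$; taking limits gives a homomorphism $\Gamma_M\to G_M$. Write $\Gamma=\Gamma_{F^+}$, $F_\infty=F(\zeta_{l^\infty})$ and $\Gamma_\infty=\Gamma_{F_\infty}$.

**2.2.1. Definition.** An *auxiliary system* $Q$ is a set of $n\ge0$ sequences $w=(w_N)$ of finite places of $\overline F$. For each $N$, the places of $F^+$ below the $w_N$ must be distinct, outside $S$, split in $F$, and of norm $\equiv1\bmod l^{2N}$. They form a set $Q_N$. We fix lifts $\phi_w=(\phi_{w,N})$ of Frobenius and $\tau_w=(\tau_{w,N})$ of a generator of tame inertia.

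Let $g\in\Gamma_\infty$. By Chebotarev's theorem we can add a sequence $w$ to $Q$ so that $\phi_{w,N}$ and $g_N$ agree in every quotient of $G_{F^+,S\cup Q_N}$ of order at most $N$. We call this *adding a place for $g$*.

Let $R_N$ be the deformation ring of $\bar r$ on $G_{F^+,S\cup Q_N}$, with the conditions $R_u$ at $S$. The group $\Theta$ acts on it. By [ANT, §3.2], $R_N^\Theta$ is topologically generated by the coefficients of the characteristic polynomials of elements of $G_F$. It therefore acts on the spaces of automorphic forms with any level at $Q_N$.

The embedding dimensions of the $R_N$ are bounded. Let $R_\infty$ be the quotient of $\prod R_N$ by the ideal of sequences which, for each $m$, lie in $\mathfrak m_{R_N}^m$ for almost all $N$. It is a complete noetherian local ring, and $R_\infty/\mathfrak m^m\simeq R_N/\mathfrak m^m$ for almost all $N$. It carries $r:\Gamma\to\mathcal G_d(R_\infty)$, whose restriction to $\Gamma_F$ we denote by $\rho$. The matrices $\rho(\phi_w)$ and $\rho(\tau_w)$ commute, since the norms of the $w_N$ tend to $1$. Put
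$$\Lambda=\mathcal O[[x_w:w\in Q]],\qquad P_Q=R_\infty^\Theta[[x_w:w\in Q]].$$

The finite map $P_Q\to R_\infty[[x]]$ is étale wherever $\rho$ is absolutely irreducible. Indeed, by Schur's lemma the inertia group of such a prime in $\Theta/\{\pm1\}$ is trivial.

**2.2.2. Proposition.** *There are $P_Q$-modules $M_Q(H,W)$, functorial in $W$, with the following properties.*

1. *They are finite free over $\Lambda$. One has $M_\emptyset=\mathcal S$, and $M_{Q'}/(x_w:w\notin Q)=M_Q$ for $Q\subset Q'$.*
2. *$M_Q(H,W)/\varpi$ depends only on $W/\varpi$.*
3. *They are killed by $\operatorname{tr}\big(\rho(\phi_w)^a(\rho(\tau_w)-1-x_w\rho(\phi_w))\big)$ for all $w\in Q$ and $a\ge0$.*
4. *$\mathcal M_Q=M_Q(J',\xi)[1/l]$ has a commuting action of $\mathcal H(G_S,J')$, and $M_Q(J,W)[1/l]=(\mathcal M_Q\otimes\sigma)^J$. It has a perfect $\Lambda[1/l]$-valued pairing for which $P_Q$ is self-adjoint and the adjoint of a Hecke operator is its transpose.*

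*Proof.* *The Hecke algebra at $w_N$.* Fix $N$, and let $q$ be the order of the residue field $k_w$ at $w_N$. Put $\Delta_w=(k_w^\times\otimes\mathbb Z/l^N)^d$ and $\mathrm{Iw}_1=\ker(\mathrm{Iw}\to\Delta_w)$. The Hecke algebra of $\mathrm{Iw}_1$ has a basis $T_\nu$ indexed by $\widetilde W_w=(\mathbb Z^d\times\Delta_w)\rtimes\mathfrak S_d$. It satisfies the relations of the pro-$p$ Iwahori algebra [Vi]: $T_\nu T_{\nu'}=T_{\nu\nu'}$ when the lengths add, and
$$T_s^2=q+T_s\sum_{a\in k_w^\times}T_{\alpha_s^\vee(a)}$$
for the simple affine reflections $s$. The last sum is divisible by $(q-1)/l^N$, hence by $l^N$. Modulo $l^N$, the Hecke algebra is thus the group algebra of $\widetilde W_w$.

Let $\mathcal S_N(W)$ be the space of forms with level $\mathrm{Iw}_1$ at $Q_N$, taken modulo $l^N$. Let $\phi_{w,i},\tau_{w,i}\in\widetilde W_w$ be the images of $\phi_{w,N},\tau_{w,N}$ under local class field theory, placed in the $i$-th diagonal entry. By local–global compatibility, the trace of an element of the Weil group acts by the sum of the $d$ corresponding Bernstein elements [ACC, §2.2]. Hence on $\mathcal S_N(W)$,
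$$\operatorname{tr}\rho(\phi_{w,N}^a\tau_{w,N}^b)=\sum_i\phi_{w,i}^a\tau_{w,i}^b .\tag{2}$$

*The modules at level $N$.* Put $\Lambda_N=\Lambda/\mathfrak m_\Lambda^N$ and
$$M'_N(W)=\big(\mathcal S_N(W)\otimes_{\mathcal O}\Lambda_N\big)/(\tau_{w,i}-1-x_w\phi_{w,i})_{w,i},\qquad M_N(W)=M'_N(W)^{\mathfrak S_d^{\,n}} .$$
Taking invariants is exact because $l>d$. The group $\Delta=\prod\Delta_w$ acts freely on the double coset space. So the trace identifies $\Delta_w$-coinvariants with forms of Iwahori level at $w_N$. The $\mathfrak S_d$-invariants of these are the spherical forms, since $[GL_d(\mathcal O_w):\mathrm{Iw}]\equiv d!$ is a unit. Thus setting $x_w=0$ removes $w$. In particular $M_N(W)/(x)=\mathcal S(H,W)/\varpi^N$.

*Freeness and duality.* In (1), replace $f'(\bar g)$ by $(T_{w_\circ}f')(\bar gw_\circ)$, with $w_\circ$ placed at every place of $Q_N$. This pairs $\mathcal S_N(W)$ with $\mathcal S_N(W^*)$, and the adjoint of $T_\nu$ is $T_{{}^t\nu}$. So the $\phi_{w,i}$ and $\tau_{w,i}$ are self-adjoint.

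Put $t_{w,i}=\tau_{w,i}-1$. Let $(f,f')$ be the image of $\sum_{\gamma\in\Delta}[f,\gamma f']\gamma^{-1}$ in the quotient $\mathcal O[[t]]/(\varpi,t)^N$ of $(\mathcal O/l^N)[\Delta]$. This pairing is $\mathcal O[[t]]$-bilinear. Define
$$\langle f,f'\rangle=\sum_{\mathbf j=(j_{w,i})}\Big(\prod_{w,i}x_w^{j_{w,i}}\Big)\cdot\Big(\text{coefficient of }t^{\mathbf j}\text{ in }(f,\phi^{\mathbf j}f')\Big)\in\Lambda_N .$$
The coefficient is defined modulo $\varpi^{N-|\mathbf j|}$, which is sufficient. Shifting $\mathbf j$ gives $\langle f,t_{w,i}f'\rangle=x_w\langle f,\phi_{w,i}f'\rangle$, and likewise in the first variable. So we obtain a $\Lambda_N$-bilinear pairing on $M'_N(W)\times M'_N(W^*)$.

Modulo $(x)$, its restriction to $M_N(W)\times M_N(W^*)$ is $(d!)^n$ times (1). These two modules therefore have generating sets, of cardinality $h=\operatorname{rank}\mathcal S(H,W)$, with invertible Gram matrix. Hence they are free of rank $h$ and dual to each other.

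*The limit.* Define $M_Q(H,W)$ from the $M_N(W)$ as we defined $R_\infty$, using the powers of $\mathfrak m_\Lambda$. It is free of rank $h$ over $\Lambda$.

A product of $|\Theta|$ eigenvectors for $\Theta$ has a non-empty invariant subproduct. Hence $\mathfrak m_{R_N}^{m|\Theta|}\cap R_N^\Theta\subset\mathfrak m_{R_N^\Theta}^m$. Also $\mathfrak m_{R_N^\Theta}^{hm}M_N\subset\mathfrak m_\Lambda^mM_N$. So the action of $\prod R_N^\Theta$ factors through $R_\infty^\Theta$.

Properties 1 and 2 are now clear, and 3 follows from (2). The maps needed for 4 are the Hecke operators at $S$, restriction and trace between $J$ and $J'$, and changes of lattice. They commute with the construction, and their denominators do not depend on $N$. ∎

### 2.3. The automorphic locus

Let $R_\infty^\square$ be the version of $R_\infty$ framed at $S$. It is an $R^{\rm loc}$-algebra, and a power series ring over $R_\infty$ in $d^2|S|$ variables. Let $\mathcal A_Q\subset\operatorname{Spec}R^\square_\infty[[x]]$ be the inverse image of the support of $M_Q(J',\xi)$.

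If we forget the framing, every irreducible component of $\mathcal A_Q$ is finite and surjective over $\operatorname{Spec}\Lambda$. This follows from freeness and from the fact that the fibres over $\operatorname{Spec}P_Q$ are $\Theta$-orbits. So $\mathcal A_Q$ is equidimensional of dimension
$$e_Q=1+n+d^2|S| .$$
Moreover each component $Y$ contains a *classical point*: a point of characteristic zero with $x=0$, attached to some $\Pi$. By Lemma 1.2.1, $Y$ maps into a unique component of $R^{\rm loc}$, and that component has the types of $\Pi$.

Let $\mathcal A^0_Q$ be the union of the $Y$ whose types at $S_0$ are those of $\pi$. Its classical points have cuspidal base change, hence multiplicity one.

Let $Q\subset Q'$. By dimension, the equations $x_w=0$ for $w\notin Q$ cut each component of $\mathcal A_{Q'}$ in a union of components of $\mathcal A_Q$. They therefore cut $\mathcal A^0_{Q'}$ in $\mathcal A^0_Q$.

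**2.3.1. Lemma.** *Let $Y$ be a component of $\mathcal A_Q$, with classical point $\Pi$ and with image $\overline Y$ in $\operatorname{Spec}P_Q$. There is $c_Y>0$ such that, for every idempotent $\varepsilon\in\mathcal H(G_S,J')$, the generic stalk of $\varepsilon\mathcal M_Q$ along $\overline Y$ has length $c_Y\dim\varepsilon\Pi_S$.*

*If $Y\subset\mathcal A_Q^0$, then $c_Y=1$ and this stalk is a vector space over the function field of $\overline Y$. It is absolutely irreducible under any algebra of Hecke operators for which $\varepsilon\Pi_S$ is so.*

*Proof.* The completion $\widehat{\mathcal M}$ of $\mathcal M_Q$ at $\Pi$ is finite free over $L[[x]]$. Its fibre is a sum of $m(\Pi)$ copies of the absolutely simple module $\Pi_S^{J'}$, where $m(\Pi)$ is the multiplicity. So the $L[[x]]$-algebra generated by $P_Q$ and the Hecke operators is a matrix algebra over a local ring, with $P_Q$ central. It follows that
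$$\varepsilon\widehat{\mathcal M}\simeq M_\Pi^{\oplus\dim\varepsilon\Pi_S}$$
for a fixed $P_Q$-module $M_\Pi$, free of rank $m(\Pi)$ over $L[[x]]$. This proves the first claim. If $m(\Pi)=1$, then $P_Q$ acts through $L[[x]]$, and the other claims follow from Nakayama's lemma. ∎

Call $g\in\Gamma_\infty$ *regular for $Q$* if $\rho(g)$ has distinct eigenvalues at every generic point of $\mathcal A_Q$. It is then regular for every larger system. Suppose that $w$ was added for a regular element. Then $\rho(\phi_w)$ has generically distinct eigenvalues and commutes with $\rho(\tau_w)$. By Proposition 2.2.2(3), the equation
$$\rho(\tau_w)=1+x_w\rho(\phi_w)\tag{3}$$
holds on the reduced automorphic locus of every system containing $w$.

**2.3.2. Lemma.** *There is $g_0\in G_{F_\infty}$, regular for the empty system, with the following property. If $Q_0$ consists of one place added for $g_0$, then every coset of a finite index subgroup of $\Gamma_\infty$ contains an element regular for $Q_0$.*

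*Proof.* Let $\Pi$ be one of the finitely many classical points. Let $\mathsf H\supset\mathsf H_\infty$ be the identity components of the Zariski closures of $\rho_\Pi(G_F)$ and $\rho_\Pi(G_{F_\infty})$. Then $\mathsf H$ is reductive and $\mathsf H_\infty$ contains its derived group. The Hodge–Tate weights are distinct, so a maximal torus of $\mathsf H$ has $d$ distinct weights.

They remain distinct on the corresponding maximal torus of $\mathsf H_\infty$. Otherwise a power of the ratio of two of them would define a non-trivial character of $\mathsf H/\mathsf H_\infty$. On a small open subgroup of $G_F$, this is a Hodge–Tate character factoring through the cyclotomic extension. It is therefore a power of $\epsilon$ up to finite order. By purity it has weight zero, so it has finite order, a contradiction.

Distinct characters are linearly independent. So each non-trivial integral linear relation among the eigenvalues defines a proper subvariety of $\mathsf H_\infty$. By Baire's theorem there is $g_0\in G_{F_\infty}$ such that, for every $\Pi$, the eigenvalues of $\rho_\Pi(g_0)$ are linearly independent over $\mathbb Q$.

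Let $Q_0=\{w\}$, and let $Y$ be a component of $\mathcal A_{Q_0}$. Near a classical point, let $\alpha_i$ be the eigenvalues of $\rho(\phi_w)$. Since
$$\prod(1+x_w\alpha_i)^{n_i}\equiv1+x_w\sum n_i\alpha_i \pmod{x_w^2},$$
equation (3) shows that the eigenvalues of $\rho(\tau_w)$ are multiplicatively independent at the generic point of $Y$. The Zariski closure $\mathsf H_Y$ of $\rho(\Gamma_\infty)$ at that point thus contains a maximal torus of $GL_d$.

Every connected component of $\mathsf H_Y$ contains an element normalising this torus. It then contains all monomial matrices with a given permutation, and so contains matrices with distinct eigenvalues.

Finally, take the closure of $\Gamma_\infty$ in $\prod_Y\mathsf H_Y$, over a common algebraically closed field. A coset of a finite index subgroup is dense in a union of its connected components. On each of these, regularity for all $Y$ is a dense open condition. ∎

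From now on, every system is obtained from $Q_0$ by adding places for regular elements.

### 2.4. Transversality

Let $B_Q$ be the quotient of $R_\infty^\square[[x]]$ by the equations (3), and put $X_Q=\operatorname{Spec}B_Q\supset\mathcal A_Q$. If $Q\subset Q'$, then $X_Q$ is defined in $X_{Q'}$ by the vanishing of the new $x_w$.

Conditions 1 and 2 give $H^0(G_{F^+},\operatorname{ad}\bar r(1))=0$. By [CHT, Corollary 2.2.12 and Lemma 2.3.4], the ring framed at $S\cup Q_N$ has a presentation over the product of its local rings with $\delta$ more relations than variables. The number of variables is bounded.

In the limit, (3) replaces the local ring at $w$ by a power series ring in $1+d^2$ variables. Forgetting the framing at $w$ adds $d^2$ relations. Hence
$$B_Q=R^{\rm loc}[[y_1,\dots,y_a]]/(f_1,\dots,f_b),\qquad a-b=n-\delta.\tag{4}$$

Let $\Omega$ be the module of continuous differentials of $B_Q$ over $R^{\rm loc}$. Call a point of $X_Q$ *transverse* if the fibre of $\Omega$ there has the least possible dimension $n-\delta$. Equivalently, $(\partial f_j/\partial y_i)$ has rank $b$. This is an open condition. It persists when $Q$ is enlarged, because each new $x_w$ raises the dimension of the fibre by at most one.

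The map $R^{\rm loc}\to R^{\rm loc}[[y]]$ is regular, by excellence. At a transverse point, the $f_j$ are part of a regular system of parameters of the fibre. So $R^{\rm loc}\to B_Q$ is flat with geometrically regular fibres on the transverse locus.

Call a point *degenerate* if $\rho|_{\Gamma_\infty}$ is not absolutely irreducible there. This is a closed condition.

**2.4.1. Lemma.** *A non-degenerate point $\mathfrak p\in X_Q$ of dimension at most one is transverse in $X_{Q'}$ for some $Q'\supset Q$.*

*Proof.* Choose a local homomorphism $B_Q\to A$ with kernel $\mathfrak p$, where $A$ is the ring of integers of a local field $\mathsf K$. Put $A_m=A/\mathfrak m_A^m$. For each $m$ and almost all $N$ we obtain a lift of $\bar r$ to $A_m$ on $G_{F^+,S\cup Q_N}$. Let $V_m$ be its adjoint representation, which is self-dual under the trace pairing.

An element of $\operatorname{Hom}(\Omega,A_m)$ is a class in $H^1(G_{F^+,S\cup Q_N},V_m)$ with a trivialisation at each $u\in S$. At $w_N$ the class must lie in the subgroup $\mathcal L_w$ of deformations which satisfy (3) for some deformation of $x_w$, necessarily unique. Such local cocycles are freely parametrised by the deformations of $\rho(\phi_w)$ and $x_w$. Hence $|\mathcal L_w|=|A_m|\cdot|H^0(G_{w_N},V_m)|$.

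Let $\mathsf E_m$ be the ultraproduct of the groups $H^1(G_{F^+,S\cup Q_N},V_m(1))$. It is finite. Let $\mathrm{Sel}_m\subset\mathsf E_m$ be the subgroup orthogonal to all the $\mathcal L_w$. The Greenberg–Wiles formula gives
$$|\operatorname{Hom}(\Omega,A_m)|=|A_m|^{\,n-\delta}\,|\mathrm{Sel}_m| .$$
So it suffices to add places until $|\mathrm{Sel}_m|$ is bounded.

As $H^0(V_1(1))=0$, we have $\mathsf E_m=\mathsf E_{m+1}[\mathfrak m_A^m]$. The union of the $\mathsf E_m$ is thus the sum of a finite module and $(\mathsf K/A)^h$, for some $h$. Its Tate module $\varprojlim\mathsf E_m\simeq A^h$ embeds in $H^1(\Gamma,M_d(\mathsf K)(1))$. Indeed, a cocycle which is a coboundary on all sequences in $\Gamma$ is a coboundary for almost all $N$.

Restriction to $\Gamma_\infty$ is injective on this $H^1$. The $\Gamma_\infty$-invariants are the scalars, and the abelian group $\Gamma/\Gamma_\infty$ acts on them by a character which is non-trivial by condition 2.

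Suppose that a cocycle $z$ satisfies $\operatorname{tr}(z(g)\rho(g))=0$ for all $g\in\Gamma_\infty$. Extend $g\mapsto z(g)\rho(g)$ linearly to a derivation $\partial:\mathsf K[\Gamma_\infty]\to M_d(\mathsf K)$. For $\gamma\in\ker\rho$ and any $\gamma'$ in the group algebra,
$$\operatorname{tr}(\partial(\gamma)\rho(\gamma'))=\operatorname{tr}\partial(\gamma\gamma')=0 .$$
So $\partial$ factors through $M_d(\mathsf K)$ and is inner. Thus $z$ is a coboundary.

For a basis $z_1,\dots,z_h$ of the Tate module we can therefore find $g_1,\dots,g_h\in\Gamma_\infty$ with
$$\det\big(\operatorname{tr}(z_i(g_j)\rho(g_j))\big)\ne0 .$$
This persists on cosets of a finite index subgroup, so by Lemma 2.3.2 we may take the $g_j$ regular. Add places for them.

At $\mathfrak p$ the new $x_w$ vanish. So each new $\mathcal L_w$ is generated by the unramified classes and a class with value $\rho(\phi_w)$ on $\tau_w$. Its orthogonal consists of the unramified classes $z$ with $\operatorname{tr}(z(\phi_w)\rho(\phi_w))=0$. The new $\mathrm{Sel}_m$ thus lies in the common kernel on $\bigcup\mathsf E_m$ of the forms $z\mapsto\operatorname{tr}(z(g_j)\rho(g_j))$. This kernel is finite. ∎

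### 2.5. The reducible locus

**2.5.1. Lemma.** *There is a system $Q$ such that the degenerate locus of $\mathcal A_Q^0$ is empty or has dimension at most $e_Q-\kappa$.*

*Proof.* *Reduction to $F'$.* The group $\operatorname{Gal}(F_\infty/F)$ is procyclic. So condition 1 and Clifford theory show that $\bar\rho|_{G_{F_\infty}}$ is multiplicity free.

We claim that $\rho|_{\Gamma_{F'}}$ is absolutely reducible at every degenerate point. We may assume that $\rho$ is absolutely irreducible on $\Gamma_F$. Its restriction to $\Gamma_\infty$ is multiplicity free. So $\rho$ is induced from a proper normal subgroup $\Gamma'\supset\Gamma_\infty$ of index at most $d$.

The trace of $\bar\rho$ then vanishes outside $\Gamma'$. As $l>d$, every character of $\Gamma_F/\Gamma'$ with values in $\bar k^\times$ is a self-twist of $\bar\rho$. Such a character factors through the image of $\bar\rho$ and is trivial on $G_{F_\infty}$, so it is a power of $\bar\epsilon$. Hence $\Gamma_{F'}\subset\Gamma'$, proving the claim.

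If $S_0=\emptyset$, then $F'=F$ and $\bar\rho$ is irreducible, so there is no degenerate point. Assume now that $|S_0|\ge\kappa$.

*Choice of places.* Take primes of $F'$ above $\kappa$ distinct places of $S_0$, and let $\beta_1,\dots,\beta_\kappa$ generate positive powers of them. For $\beta\in F'^\times$, let $k_\beta:G_{F_\infty}\to\mathbb Z_l(1)\simeq\mathbb Z_l$ be the Kummer character. We view it also on $\Gamma_\infty$. Let $\sigma,\sigma'$ run through $\operatorname{Gal}(F'/F^+)$. The $\sigma\beta_i$ are supported on distinct primes. Looking at inertia, we see that the map $(k_{\sigma\beta_i})_{i,\sigma}$ has open image.

Fix a decomposition $\bar\rho|_{G_{F'}}=\bar\varrho_1\oplus\bar\varrho_2$, of dimensions $d_1,d_2>0$. We choose regular $g_1,\dots,g_\kappa\in\Gamma_\infty$ such that
$$d_2\operatorname{tr}\bar\varrho_1(g_j)\neq d_1\operatorname{tr}\bar\varrho_2(g_j)\ \text{ for all }j,\qquad \det\big(k_{\sigma'^{-1}\sigma\beta_i}(g_j)\big)_{(i,\sigma),(j,\sigma')}\ne0 .\tag{5}$$
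The first condition defines a non-empty open subset of $G_{F_\infty}$, by independence of characters. The determinant is a non-zero polynomial in the $k_{\sigma\beta_i}(g_j)$, since the matrix specialises to the identity. So (5) holds on a non-empty open set, and Lemma 2.3.2 gives regularity. Add places $w_1,\dots,w_\kappa$ for the $g_j$. Do this for each of the finitely many decompositions.

*The bound.* Forget the framing, and let $Z$ be an irreducible component of the degenerate locus of $\mathcal A^0_Q$. At its generic point the semisimplification of $\rho|_{\Gamma_{F'}}$ is a sum $\varrho_1\oplus\varrho_2$. The characteristic polynomials of the summands lie in the normalisation of $Z$ in a finite extension, which is local. Thus every point of $Z$ has such a splitting, with the same reductions $\bar\varrho_1,\bar\varrho_2$. Let $w_1,\dots,w_\kappa$ be the places chosen for them.

It suffices to show that the $n+1-\kappa$ equations
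$$\varpi=0,\qquad x_w=0\quad(w\ne w_1,\dots,w_\kappa)$$
cut $Z$ down to its closed point. If not, there is a point of dimension one satisfying them, with values in some $A=k'[[t]]$. Let $\psi$ be the projection of $(\det\varrho_1)^{d_2}(\det\varrho_2)^{-d_1}$ to the torsion-free group $1+tA$. It is a continuous function of $\rho$. So $\psi\bmod t^m$ comes from a continuous character $\psi_N$ of $G_{F',S\cup Q_N}$, for almost all $N$. We examine $\psi$ place by place.

- Above $S_0$, it is trivial on decomposition groups. The lifts of a fixed square integrable type have semisimplifications which are unramified twists of each other. So the ratios of the eigenvalues of any element of the Weil group are constant along the component. The values of $\psi$ are thus algebraic over $k$, and equal to $1$.
- Above $\Sigma$, it is unramified, since the local units have finite pro-$l$ quotient.
- Above $l$, it is unramified. As $R_u$ is reduced and flat, $\rho\bmod t^m$ is a quotient of lattices in a representation with fixed Hodge–Tate bounds, semistable over a fixed extension. It is killed by $l$. By [CL], a ramification subgroup independent of $m$ acts trivially on it. So $\psi$ has finite order on the local units.
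- Above $w\ne w_1,\dots,w_\kappa$, it is unramified by (3).

Apply the reciprocity law for $\psi_N$ to $\sigma\beta_i$, and pass to the limit. The class of a unit at $w_{j,N}$ modulo $l^m$-th powers is given by its Kummer character at Frobenius. Lifting the $\sigma'$ to $G_{F^+}$, we obtain constants $c_j\in\mathbb Z_l^\times$ with
$$\prod_{j,\sigma'}\psi(\sigma'\tau_{w_j}\sigma'^{-1})^{\,c_j\,k_{\sigma'^{-1}\sigma\beta_i}(g_j)}=1\qquad\text{for all }i,\sigma .$$
By (5), $\psi(\tau_{w_j})=1$. By (3), this says that
$$\det\big(1+x_{w_j}\varrho_1(\phi_{w_j})\big)^{d_2}=\det\big(1+x_{w_j}\varrho_2(\phi_{w_j})\big)^{d_1}.$$
By (5) again, the difference of the two sides is $x_{w_j}$ times a unit. So $\varpi$ and all the $x_w$ vanish at our point. This contradicts finiteness over $\Lambda$. ∎

Call a point *good* if it is transverse and non-degenerate, and *bad* otherwise.

**2.5.2. Proposition.** *There is a system $Q$ such that the bad locus of $\mathcal A_Q^0$ is empty or has dimension at most $e_Q-\kappa$.*

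*Proof.* Start with the system $Q_1$ of Lemma 2.5.1. A closed set not contained in the degenerate locus has a non-degenerate point of dimension at most one. By Lemma 2.4.1 and noetherian induction, there is $Q\supset Q_1$ for which all non-degenerate points of $\mathcal A^0_{Q_1}$ are transverse. The $e_Q-e_{Q_1}$ new variables then cut the bad locus of $\mathcal A_Q^0$ down to the degenerate locus of $\mathcal A^0_{Q_1}$. Krull's principal ideal theorem gives the bound. ∎

## 3. Proof of the main theorem

Fix $Q$ as in Proposition 2.5.2, and drop it from the notation.

### 3.1. Automorphic components

For a component $C$ of $R^{\rm loc}$, let $X_C$ be its inverse image in $X$. Put $a(C)=1$ if some component of $\mathcal A^0$ maps into $C$, and $a(C)=0$ otherwise.

**3.1.1. Proposition.** *If $a(C)=1$, then $X_C$ is irreducible and is a component of $\mathcal A^0$. For every $v\in\Sigma$, it has a good point above the closed point of $\operatorname{Spec}R_v$.*

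*Proof.* Let $Y\subset X_C$ be a component of $\mathcal A^0$. At a good point of $Y$, the presentation (4) shows that every component of $X_C$ has dimension $\dim C+n-\delta=e$. So $Y$ is a component of $X_C$.

Let $\widetilde R$ be the normalisation of the ring of $C$. It is a complete local domain. Put $\widetilde X=\operatorname{Spec}\widetilde R[[y]]/(f_1,\dots,f_b)$, which is finite and surjective over $X_C$. Choose a component $\widetilde Y$ mapping onto $Y$.

Grothendieck's connectedness theorem [BR] says that $b$ equations in a complete local domain of dimension $e+b$ define a scheme connected in dimension $e-1$. So if $\widetilde X$ had other components, they would meet $\widetilde Y$ in dimension at least $e-1$. This intersection would contain a point above a good point. But there $\widetilde X$ is regular over the normal ring $\widetilde R$, hence normal, so only one component passes through it. Therefore $X_C=Y$ as sets.

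The fibre of $Y$ over the closed point of $\operatorname{Spec}R_v$ is cut out set-theoretically by $d^2+1<\kappa$ equations. It is thus not contained in the bad locus. ∎

### 3.2. Raising the level

Fix $v\in\Sigma$. Write the components of $R^{\rm loc}$ as $C_v\times D$, where $D$ is a product of components at $S\setminus\{v\}$.

Let $\sigma^v$ be the virtual representation of $J^v$ which is trivial at $S_l$, equal to $\sigma_{\mathsf t(\pi_u)}$ at $u\in S_0$, and equal to $\sigma_1$ at $\Sigma\setminus\{v\}$. Let $m(D)$ be the virtual dimension of $(\Pi^v\otimes\sigma^v)^{J^v}$, for $\Pi^v$ generic with the types of $D$. Then $m(D)\ge0$, and $m(D)=0$ unless $D$ has the types of $\pi$ at $S_0$.

**3.2.1. Proposition.** *Suppose that $m(D)>0$ and that $\lambda$ is obtained from $\lambda'$ by merging two parts. Then $a(C_{\lambda'}\times D)\le a(C_\lambda\times D)$.*

*Proof.* Suppose that the left side is $1$ and the right side is $0$. Put $Y=X_{C_{\lambda'}\times D}$, and take a good point $\mathfrak p\in Y$ above the closed point of $\operatorname{Spec}R_v$.

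Let $z_v$ be as in Proposition 1.2.2(3). The closed set $\overline{\{z_v\}}\times D\simeq D$ contains the image of $\mathfrak p$. By flatness at $\mathfrak p$, its generic point lifts to a good point $\eta$. Choose a closed point $z$ of $\overline{\{\eta\}}[1/l]$ which is good and whose image away from $v$ is a regular point of the product of the local rings. Then, for a finite extension $L'/L$,
$$\widehat{\mathcal O}_{X,z}\simeq L'[[a,b,s_1,s_2,\dots]]/(ab)$$
in finitely many variables. The branch $b=0$ is $Y$. Its ring $A=\widehat{\mathcal O}_{Y,z}$ is regular, and $a\notin\mathfrak m_A^2$.

A component of $\mathcal A$ through $z$ maps into $C_{\lambda'}\times D$ or $C_\lambda\times D$. It thus belongs to $\mathcal A^0$, and by assumption it equals $Y$.

Let $\varepsilon$ be the idempotent of $\mathrm{Iw}_v\times\prod_{u\ne v}J_1(c_u)$, where the $c_u$ are the conductors of $D$. This group contains $J'$. For a classical point $\Pi$ on $Y$, the space $\varepsilon\Pi_S\simeq\Pi_v^{\mathrm{Iw}}$ is absolutely irreducible under the Iwahori algebra $\mathcal H$ at $v$. By Proposition 2.2.2(4), §1.1(c) and the remark in §1.1, the module $\varepsilon\mathcal M$ has a perfect $\Lambda[1/l]$-valued pairing for which $P_Q$, the $T_i$ and the $X_j$ are self-adjoint.

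Let $\bar z\in\overline Y$ be the images of $z\in Y$ in $\operatorname{Spec}P_Q$. The module $\varepsilon\mathcal M$ is projective over $\Lambda[1/l]$, so it has no embedded primes. By Lemma 2.3.1, its completion at $\bar z$ is a module over $\overline A=\widehat{\mathcal O}_{\overline Y,\bar z}$. The map $\overline A\to A$ is formally smooth, by the étaleness noted in §2.2. So $\overline A$ is regular.

The completed module is maximal Cohen–Macaulay, hence free over $\overline A$. Moreover $\overline A$ is finite over a completed local ring $\widehat\Lambda$ of $\Lambda[1/l]$, and $\operatorname{Hom}_{\widehat\Lambda}(\overline A,\widehat\Lambda)\simeq\overline A$. So the pairing comes from a perfect $\overline A$-valued one.

After extending scalars to $A$, we have a module satisfying the hypotheses of Lemma 1.1.1. Generic irreducibility comes from Lemma 2.3.1. The identity $\prod(t-X_j)=\prod(t-\alpha_j)$ holds at each level $N$ by local–global compatibility, and so holds in the limit.

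Now $\alpha_i-q\alpha_j=a$, while $\alpha_j-q\alpha_i$ is a unit. The lemma says that $a$ is a unit times a square. This contradicts $a\in\mathfrak m_A\setminus\mathfrak m_A^2$. ∎

### 3.3. Lowering the level

**3.3.1. Proposition.** *If $m(D_0)>0$, then $a(C_\lambda\times D_0)$ does not depend on $\lambda$.*

*Proof.* We may assume that one of these numbers is $1$. Take a good point $\mathfrak p$ on the corresponding $X_C$, above the closed point of $\operatorname{Spec}R_v$. Let $Z$ be a component of $D_0\otimes k$ containing its image away from $v$. We write $\operatorname{ord}_Z(D)$ for the multiplicity of $Z$ in $D\otimes k$, and use the same notation at $v$.

Fix any $\lambda$. The set $\overline C_\lambda\times Z$ contains the image of $\mathfrak p$. By flatness, its generic point lifts to a good point $\eta$ which is generic in its fibre. That fibre is regular, so its local ring at $\eta$ is a field. Hence, for every component $C_v\times D$,
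$$\operatorname{length}\big(\mathcal O_{X_{C_v\times D},\eta}/\varpi\big)=\operatorname{ord}_{\overline C_\lambda}(C_v)\operatorname{ord}_Z(D).\tag{6}$$

Let $\mathcal N(W)$ be the pullback of $M(J,W)$ to $R_\infty^\square[[x]]$. The pullback is flat at $\eta$, so $\mathcal N(W)_\eta$ has no $\varpi$-torsion. Its support has dimension at most one. Therefore
$$\operatorname{length}\big(\mathcal N(W)_\eta/\varpi\big)=\sum_{Y\ni\eta}\operatorname{length}_Y\mathcal N(W)\cdot\operatorname{length}(\mathcal O_{Y,\eta}/\varpi),\tag{7}$$
where $Y$ runs through the components of $\mathcal A$.

Apply (7), extended linearly, to $\xi\otimes\sigma^v\otimes\sigma_1$ and $\xi\otimes\sigma^v\otimes\sigma_\chi$. The standard lattices in $\sigma_1$ and $\sigma_\chi$ are isomorphic modulo $\varpi$. So the left sides agree, by Proposition 2.2.2(2).

On the right sides we use Lemma 2.3.1. The components outside $\mathcal A^0$ contribute zero, by the choice of $\sigma^v$. The others are the $X_C$ with $a(C)=1$, and they have $c_Y=1$. Put
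$$E(C_v)=\sum_Da(C_v\times D)\,m(D)\operatorname{ord}_Z(D).$$
Using (6) and Proposition 1.2.2(1), we get
$$m(\sigma_1,C_\lambda)\operatorname{ord}_{\overline C_\lambda}(C_\lambda)\,E(C_\lambda)=\operatorname{ord}_{\overline C_\lambda}(C_\chi)\,E(C_\chi).$$
The two coefficients are equal and non-zero, by Proposition 1.2.2(2). So $E(C_\lambda)=E(C_\chi)$ for every $\lambda$.

Every $\lambda$ is obtained from $(1,\dots,1)$ by merging parts. By Proposition 3.2.1, each term of $E(C_{(1,\dots,1)})$ is at most the corresponding term of $E(C_\lambda)$. The sums are equal, so all the terms are equal. Since $m(D_0)\operatorname{ord}_Z(D_0)>0$, the proposition follows. ∎

**3.3.2. Corollary.** *Let $C$ be a component of $R^{\rm loc}$ which contains $r_\pi$ at $S_l\cup S_0$ and has unipotent types at $\Sigma$. The deformation ring of $\bar r$ on $G_{F^+,S}$ with local conditions $C$ is finite over $\mathcal O$. Its $\overline{\mathbb Q}_l$-points are irreducible on $G_F$ and come from RACSDC representations.*

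*Proof.* The component containing $r_\pi$ has $a=1$. Changing one place of $\Sigma$ at a time gives $a(C)=1$. Hence $X_C\subset\mathcal A^0$ by Proposition 3.1.1. Setting $x=0$ gives finiteness and automorphy. The points are irreducible because either $\bar\rho$ is irreducible, or they are semisimple and indecomposable at $S_0$. ∎

### 3.4. Descent

We now drop the assumptions of §2.1.

*Proof of Theorem 1.3.1.* Let $S$ be a finite set containing $\Sigma$, the places above $l$, the place $u_0$ below $v_0$ in case (ii), and the places where $\pi$ or $F/F^+$ ramifies. For $u\in S\setminus\Sigma$, let $C_u$ be the component containing $r_\pi$. Let $R$ be the deformation ring of $\bar r$ on $G_{F^+,S}$ with local conditions $C_u$.

The representation $\bar r$ is odd, the Hodge types are regular, and $H^0(G_{F^+},\operatorname{ad}\bar r(1))=0$. Under these conditions [BG, Proposition 4.2.6] gives $\dim R\ge1$.

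By [CHT, Lemma 4.1.2], choose a totally real solvable Galois extension $\widetilde F^+/F^+$, linearly disjoint from the field cut out by $\bar r$ and $\zeta_l$, with the following properties.

- All places above $S$ split in $\widetilde F=F\widetilde F^+$.
- In case (ii), there are at least $\kappa$ places above $u_0$, and their completions are isomorphic to $F'_{v_0}$.
- Above every other $u\in S$ prime to $l$, the norms are $\equiv1\bmod l$, the representation $\bar\rho$ is trivial, and all lifts of $\bar r|_{G_u}$ become unipotent on inertia. This is possible because there are only finitely many types.

The restriction of $\rho_\pi$ to $G_{\widetilde F}$ is irreducible, by condition 3. For such representations, automorphy over $F$ and over $\widetilde F$ are equivalent [BLGGT, Lemma 2.2.2]. So the base change of $\pi$ satisfies the assumptions of §2.1, with $F'$ replaced by $F'\widetilde F$.

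Restriction maps each $C_u$ into a component at each place above $u$. Above $l$ and $u_0$, this component contains the restriction of $r_\pi$. Elsewhere it has unipotent type. Let $\widetilde R$ be the corresponding global deformation ring.

Since $H^0(G_{\widetilde F^+},\operatorname{ad}\bar r)=0$, restriction is injective on $H^1(\operatorname{ad}\bar r)$. So $\widetilde R\to R$ is surjective. By Corollary 3.3.2, $R$ is finite over $\mathcal O$. Having dimension at least one, it has a $\overline{\mathbb Z}_l$-point $r'$.

By the same corollary, $r'$ is irreducible and automorphic over $\widetilde F$. By solvable descent, $r'=r_{\pi'}$ for an RACSDC representation $\pi'$ of $GL_d(\mathbb A_F)$. It has the required weight and components at $S$. Outside $S$, both $r'$ and $r_\pi$ lie on the unramified component. ∎

*Proof of Corollary 1.3.3.* By [HT, Theorems VI.1.1 and VI.2.1], $\Pi$ transfers to a pair $(\psi,\pi)$, compatibly with the local correspondences at primes split in $E$. Here $\psi$ is a Hecke character of $E$, and $\pi$ lies in the discrete spectrum of $GL_d(\mathbb A_F)$. Conditions 1 and 2 force $\pi$ to be cuspidal. It is then square integrable wherever $B$ ramifies, so condition 3 holds. Corollary 1.3.2 gives $\pi'$ of unipotent type $\underline d_{\bar\rho,v}$ at $v$, with the types of $\pi$ outside $\{v,v^c\}$.

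The ratio $\omega_{\pi'}/\omega_\pi$ of the central characters is everywhere unramified and has $l$-power order. Conjugation acts by inversion on the class group of $E$, and $l$ is odd. So the restriction of this ratio to $\mathbb A_E^\times$ equals $\theta^c/\theta$ for a class group character $\theta$.

Put $\psi'=\psi\theta$. Then $\omega_{\pi'}|_{\mathbb A_E^\times}=\psi'^c/\psi'$, and $(\psi',\pi')$ has the same components at infinity as $(\psi,\pi)$. Also $\pi'$ is conjugate self-dual, and square integrable wherever $B$ ramifies. These are the conditions under which [HT, Theorems VI.1.1 and VI.2.9] descend the pair to a $\xi$-cohomological representation $\Pi'$ of $G$. At the primes split in $E$, its level is as claimed by §1.1(a) and (b). ∎
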